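\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

\title[Stability and instability of large planar shocks]{Stability and instability of large planar viscous shock waves for the three-dimensional compressible Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

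\begin{abstract}
Wang and Wang proved that weak planar viscous shocks of the barotropic Navier--Stokes equations on $\R\times\T^2$ are stable under small $H^2$-perturbations, with no zero mass condition. We extend this to shocks of any amplitude whose Reynolds number, formed with the velocity jump, is below a threshold depending only on the adiabatic exponent and on a bound for the compression ratio. We then show that unconditional stability is false. If the shear viscosity is a small enough fraction of the longitudinal viscosity, every sufficiently strong shock is nonlinearly unstable, although the corresponding Euler shock is uniformly stable. Both results rest on a criterion, valid for all amplitudes, that involves only the eigenvalues of the nonzero transverse modes. The unstable eigenvalue comes from a limit problem at infinite compression, whose critical wave number is computed exactly.
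\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper studies planar viscous shock waves of the compressible Navier--Stokes equations
\begin{equation}\label{ns}
\begin{cases}
\pa_t\rho+\dv(\rho u)=0,\\
\pa_t(\rho u)+\dv(\rho u\otimes u)+\na p=\mu\Delta u+(\mu+\lambda)\na\dv u,
\end{cases}
\end{equation}
in $\Omega=\R\times\T^2$, where $\T=\R/\mathbb Z$. The pressure is a positive multiple of $\rho^\gamma$ with $\gamma\ge1$. We regard it as a function $p(v)$ of the specific volume $v=1/\rho$. The viscosities are constants with $\mu>0$ and $2\mu+3\lambda\ge0$, and $\nu:=2\mu+\lambda$ is the longitudinal viscosity. The initial data satisfy
\begin{equation}\label{initial}
(v,u)|_{t=0}=(v_0,u_0)\to(v_\pm,u_{1\pm}e_1)\quad\text{as }x_1\to\pm\infty,
\end{equation}
and the two end states are joined by a Lax shock.

In one dimension, the energy theory of viscous shocks goes back to Matsumura--Nishihara \cite{MN} and Goodman \cite{G}, who used anti-derivatives and zero mass data. Vasseur--Yao \cite{VY} and He--Huang \cite{HH} reached arbitrary amplitude in that framework by means of an effective velocity. Mascia--Zumbrun \cite{MZ} showed that spectral stability implies stability under integrable perturbations. The strong-shock limit of the one-dimensional spectral problem is treated in \cite{HLaZ} and, for the full gas, in \cite{Hu}. The $a$-contraction method of Kang--Vasseur \cite{KV} needs neither zero mass nor integrability, and it now allows large perturbations \cite{ZZ}. These last two results concern weak shocks.

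In several dimensions, Wang--Wang \cite{WW} used $a$-contraction to prove that weak planar shocks of \eqref{ns} are stable, up to a time-dependent shift, under small $H^2$-perturbations. Later work covers oscillating perturbations \cite{Y}, the outflow problem \cite{KKL}, and the Navier--Stokes--Fourier system in the whole space \cite{HX}, again for weak shocks. For large shocks there is Zumbrun's theory \cite{Z}, which is conditional on an Evans function hypothesis. The computations of Humpherys--Lyng--Zumbrun \cite{HLyZ}, for ideal gases with the transport ratios of kinetic theory, found stability throughout the range tested; see \cite{BHLZ} for isentropic computations. Moreover, every Lax shock of the $\gamma$-law Euler system is uniformly stable in the sense of Majda \cite{Ma}. It is therefore natural to ask whether the theorem of \cite{WW} holds with no restriction on the shock.

We show that the answer is no, and that weakness can be replaced by a condition that allows any amplitude. The proofs have three main ingredients.

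\begin{itemize}
\item[i)] For the transverse average of the perturbation we use two flux variables that vanish on the translation mode. Their linear energy identity is the time derivative of the anti-derivative identity of \cite{VY,HH}, so it has a good sign at every amplitude and needs no integrability. Perturbations that are only square integrable produce cubic terms which the dissipation does not control. We remove these by a cubic correction of the energy.

\item[ii)] For the nonzero transverse modes we prove resolvent estimates based on the effective viscous flux (cf.\ \cite{Ho}). They show that a nonnegative growth bound is always attained by an eigenvalue, and that there is no such eigenvalue at small Reynolds number.

\item[iii)] When the compression ratio tends to infinity and $\mu/\nu\to0$, the slow eigenvalues are governed by a scalar second order equation on a half-line. An exact identity shows that a real unstable eigenvalue appears at wave numbers larger than $2m/\nu$, where $m$ is the mass flux.
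\end{itemize}

Section \ref{s2} describes the shock and states the results. Section \ref{s3} deduces them from a local existence result and three further propositions. These are proved in Sections \ref{s4}, \ref{s5} and \ref{s6}, which correspond to i), ii) and iii).

\section{Planar viscous shock and main results}\label{s2}

\subsection{Viscous shock wave}
We treat 1-shocks. The 2-shocks considered in \cite{WW} are obtained by the reflection $(x_1,u_1)\mapsto(-x_1,-u_1)$. Thus $\rho_-<\rho_+$, and the speed $\sigma$ and the mass flux $m$ satisfy
\[
m=\rho_\pm(u_{1\pm}-\sigma)>0,\qquad m^2=\frac{p(v_+)-p(v_-)}{v_--v_+}.
\]
The planar viscous shock is the traveling wave $(v^s,u^s)(x_1-\sigma t)$ of \eqref{ns} with these end states and $u^s=u^s_1e_1$.

All proofs are written in \emph{normalized variables}. We pass to the frame moving with speed $\sigma$, and take $\nu/m$, $mv_-$, $v_-$ and $m^2v_-$ as the units of length, velocity, specific volume and pressure. Then $m=\nu=v_-=1$, the torus has period $\ell=m/\nu$, and
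\[
v_+=\e:=\frac{\rho_-}{\rho_+}\in(0,1),\qquad p(v)=Av^{-\gamma},\qquad A=\frac{1-\e}{\e^{-\gamma}-1}.
\]
In these variables $\mu$ denotes the original ratio $\mu/\nu\in(0,\frac34]$, and the viscous operator is
\[
\cA=\na\dv-\mu\curl\curl .
\]
We write $x$ for $x_1$. The profile is $v^s=u_1^s=V(x)$, where
\begin{equation}\label{profile}
-V_x=s:=1+A-V-p(V).
\end{equation}
Set $\vr=1/V$ and $\kappa=-p'(V)$. As a function of $V$, $s$ is strictly concave with simple zeros at $\e$ and $1$. This gives the following lemma.

\begin{lemma}\label{lprofile}
Equation \eqref{profile} has a solution, unique up to translation, decreasing from $1$ to $\e$. It satisfies
\[
0<s\le1-V,\qquad s_x=(1-\kappa)s,\qquad \kappa_x=p''(V)s,\qquad \kappa(-\infty)<1<\kappa(+\infty).
\]
In particular $|\pa_x^ns|\le C_ns$, and $s$ is comparable to a decaying exponential on each half-line. If $\e\ge1/R$, then $\kappa$ and $p''(V)$ lie between positive constants depending only on $\gamma$ and $R$, and $s\le C(\gamma,R)(1-\e)^2$.
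\end{lemma}

Linearizing about the profile in the variables $U=(\phi,\psi)=(v-V,u-Ve_1)$ gives $U_t=LU$, where
\begin{equation}\label{L}
LU=\begin{pmatrix}-V\phi_x+V\dv\psi-s(\phi-\psi_1)\\ -V\psi_x+V\na(\kappa\phi)+V\cA\psi-s(\phi-\psi_1)e_1\end{pmatrix}.
\end{equation}
For $k\in\R^2$ let $L_k$ be the operator obtained by replacing $\na$ with $(\pa_x,ik)$. It acts in $L^2(\R;\mathbb C^4)$ with domain $H^1\times(H^2)^3$. Let $\Sigma$ be the set of all eigenvalues of the operators $L_k$ with $k\in\frac{2\pi}\ell\mathbb Z^2\setminus\{0\}$.

\subsection{Main results}
We call the shock \emph{stable} if there are $\eta_0,C>0$ with the following property. Whenever $\|(v_0-v^s,u_0-u^s)\|_{H^2}\le\eta_0$, problem \eqref{ns}--\eqref{initial} has a unique global solution, and there is a $C^1$ shift $X(t)$ with $X(0)=0$ such that
\[
(\phi,\psi)=(v,u)-(v^s,u^s)(x_1-\sigma t-X(t))
\]
belongs to $C([0,\infty);H^2)$ and satisfies
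\begin{gather}
\sup_{t\ge0}\|(\phi,\psi)\|_{H^2}^2+\int_0^\infty\big(\|\na\phi\|_{H^1}^2+\|\na\psi\|_{H^2}^2+|\dot X|^2\big)dt\le C\|(\phi,\psi)(0)\|_{H^2}^2,\label{st1}\\
\lim_{t\to\infty}\big(\|(\phi,\psi)(t)\|_{L^\infty}+|\dot X(t)|\big)=0.\label{st2}
\end{gather}
This is what \cite[Theorem 2.1, Proposition 3.2]{WW} prove for weak shocks.

We call the shock \emph{unstable} if there is $\eta_*>0$ such that, for some initial perturbations that are arbitrarily small in $H^2$, the solution exists up to a time $T$ at which
\begin{equation}\label{unst}
\Big\|(v,u)(T)-\int_{\T^2}(v,u)(T)\,dx_2dx_3\Big\|_{L^\infty}\ge\eta_*.
\end{equation}
At that time the solution is at distance at least $\eta_*/2$ from every planar function. So \eqref{st1} fails for every choice of shift.

The first two theorems are stated in the original variables.

\begin{theorem}\label{tstab}
For all $\gamma\ge1$ and $R>1$ there is $c_*=c_*(\gamma,R)>0$ such that the planar viscous shock is stable whenever $\rho_+/\rho_-\le R$ and
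\begin{equation}\label{Re}
\frac{\rho_-|u_{1+}-u_{1-}|}{\sqrt{\mu(2\mu+\lambda)}}\le c_*.
\end{equation}
\end{theorem}

\begin{theorem}\label{tinst}
For every $\gamma\ge1$ there is $\theta_*=\theta_*(\gamma)>0$ such that the planar viscous shock is unstable whenever
\[
\mu\le\theta_*(2\mu+\lambda),\qquad \rho_-\le\theta_*\rho_+,\qquad m\ge2\mu+\lambda .
\]
In particular, fix the state $(\rho_-,u_{1-})$ and viscosities with $\mu\le\theta_*(2\mu+\lambda)$. Then all sufficiently strong shocks from this state are unstable.
\end{theorem}

Both follow from a criterion with no restriction on the parameters.

\begin{theorem}\label{tcrit}
Consider a planar viscous shock of any amplitude.
\begin{itemize}
\item[(1)] If $\Rea z<0$ for all $z\in\Sigma$, the shock is stable.
\item[(2)] If $\Rea z>0$ for some $z\in\Sigma$, the shock is unstable.
\item[(3)] In all cases, \eqref{st1}--\eqref{st2} hold for small planar $H^2$-perturbations.
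\end{itemize}
\end{theorem}

\begin{remark}
For fixed viscosities and a fixed end state, \eqref{Re} holds for all weak shocks. Hence Theorem \ref{tstab} contains the theorem of \cite{WW}. It also applies to a shock of any given amplitude if the viscosity is large. By scaling, it applies for any viscosities if the duct is narrow, since a period $l$ multiplies the left side of \eqref{Re} by $l$.
\end{remark}

\begin{remark}
The instability is of viscous origin. Majda's condition for uniform stability reads $(\e^{-1}-1)/\kappa(+\infty)<1$. Its left side equals $(1-\e)/(\gamma(1-\e+A))$, so it always holds. Transverse instabilities of viscous shocks have been studied in other systems, such as magnetohydrodynamics \cite{BMZ}. We know of no earlier proof that a $\gamma$-law Navier--Stokes profile can be unstable.
\end{remark}

\begin{remark}
We do not compute $c_*$ or $\theta_*$, and we do not determine $\Sigma$ between the two regimes. In particular, we leave open whether all shocks are stable under Stokes' relation $2\mu+3\lambda=0$. Theorem \ref{tinst} does not conflict with the computations of \cite{HLyZ}, in which the bulk viscosity is not large.
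\end{remark}

\noindent\textbf{Notation.} $\|\cdot\|$ is the $L^2$ norm. We write $f^0$ for the average of $f$ over the torus and $f_{\ne}=f-f^0$. We use the inequalities
\begin{equation}\label{sob}
\|f_{\ne}\|\le C\|\na f\|,\qquad \|f\|_{L^\infty}^2\le C\|\na f\|\,\|f\|_{H^2};
\end{equation}
for the second see \cite[Lemma 3.2]{WW}. In Sections \ref{s3} and \ref{s4}, the constants $c,C>0$ may depend on $\gamma,\e,\mu,\ell$, but not on time.

\section{Proof of main results}\label{s3}

\subsection{Construction of the shift function}
Define $X$ by
\[
\dot X(t)=\int_\R s(x-X)\big(v^0(t,x)-V(x-X)\big)dx,\qquad X(0)=0 .
\]
For bounded $v$ the right side is bounded and Lipschitz in $X$, so $X$ exists as long as the solution does. We replace $x$ by $x-X(t)$ and set $U=(\phi,\psi)=(v-V,u-Ve_1)$. Then
\begin{equation}\label{X}
\dot X=\int_\R s\phi^0dx .
\end{equation}
With $D=\pa_t+(u-\dot Xe_1)\cdot\na$ and $r=s(\phi-\psi_1+\dot X)$, the equations become
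\begin{equation}\label{pert}
\begin{cases}
D\phi-v\dv\psi=-r,\\
D\psi+v\na\big(p(v)-p(V)\big)-v\cA\psi=-re_1 .
\end{cases}
\end{equation}
Note that $\frac d{dt}\int\rho f=\int\rho Df$. Equivalently,
\begin{equation}\label{lin}
U_t=LU-\dot Xs\,(1,e_1)+\cN,
\end{equation}
where, for small $\|\phi\|_{L^\infty}$,
\begin{equation}\label{N}
\begin{aligned}
\cN_\phi&=-(\psi-\dot Xe_1)\cdot\na\phi+\phi\dv\psi,\\
\cN_\psi&=-(\psi-\dot Xe_1)\cdot\na\psi+\phi\cA\psi-\big(vp'(v)-Vp'(V)\big)\na\phi+O(s\phi^2)e_1.
\end{aligned}
\end{equation}
Set
\[
G=\int_\Omega s(\phi^2+\psi_1^2),\qquad \cD=\|\na\phi\|_{H^1}^2+\|\na\psi\|_{H^2}^2+G,\qquad \chi=\sup_{0\le t\le T}\|U(t)\|_{H^2}.
\]
For small $\chi$, \eqref{sob}, \eqref{X} and \eqref{N} give
\begin{equation}\label{Nest}
\begin{gathered}
|\dot X|\le C\min\{\sqrt G,\|U\|_{L^\infty}\},\qquad \|U\|_{L^\infty}^2\le C\chi\sqrt\cD,\\
\|\cN\|\le C\|U\|_{L^\infty}\min\{\sqrt\cD,\|U\|_{H^2}\}.
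\end{gathered}
\end{equation}

\subsection{Proof of Theorems \ref{tstab}--\ref{tcrit}}
The first proposition is the standard local theory, which does not involve the shock strength; see \cite[Proposition 3.1]{WW}.

\begin{proposition}[Local existence]\label{plocal}
There are $\Xi,T_0>0$ such that data within distance $\Xi$ in $H^2$ of a translate of the profile give a unique solution on $[0,T_0]$. Its difference $(\phi,\psi)$ from that translate lies in $C([0,T_0];H^2)$, and $\na\psi\in L^2(0,T_0;H^2)$.
\end{proposition}

\begin{proposition}[A priori estimates]\label{papriori}
For every shock there are $\chi_0,C_0>0$ such that any solution on $[0,T]$ in this class with $\chi\le\chi_0$ satisfies
\begin{equation}\label{apriori}
\chi^2+\int_0^T\cD\,dt\le C_0\|U(0)\|_{H^2}^2+C_0\int_0^T\|U_{\ne}\|^2dt .
\end{equation}
\end{proposition}

\begin{proposition}[Non-planar modes]\label{plinear}
\ \begin{itemize}
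\item[(1)] $L$ generates a $C_0$-semigroup on $\{U\in L^2(\Omega):U^0=0\}$. If its growth bound $\omega$ is nonnegative, then $\Rea z=\omega$ for some $z\in\Sigma$.
\item[(2)] There is $c_1=c_1(\gamma,R)>0$ such that $L_k$ has no eigenvalue with $\Rea z\ge0$ if $\e\ge1/R$ and $1-\e\le c_1\sqrt\mu\,|k|$.
\end{itemize}
\end{proposition}

\begin{proposition}[Unstable eigenvalue]\label{peig}
Let $\gamma\ge1$ and let $K\subset(2,\infty)$ be compact. There is $\theta>0$ such that $L_k$ has a real eigenvalue $z>0$ whenever $\e\le\theta$, $\mu\le\theta$ and $|k|\in K$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{tcrit}]
The shift term in \eqref{lin} is planar, so
\begin{equation}\label{duh}
U_{\ne}(t)=e^{tL}U_{\ne}(0)+\int_0^te^{(t-\tau)L}\cN_{\ne}(\tau)\,d\tau .
\end{equation}

\emph{Step 1: parts (1) and (3).} In case (1), Proposition \ref{plinear} gives $\omega<0$. By \eqref{duh}, \eqref{Nest} and Young's inequality,
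\[
\int_0^T\|U_{\ne}\|^2dt\le C\|U(0)\|^2+C\chi^2\int_0^T\cD\,dt .
\]
In case (3) the solution stays planar by uniqueness, and the left side is zero. In both cases \eqref{apriori} gives $\chi^2+\int_0^T\cD\,dt\le C\|U(0)\|_{H^2}^2$ as long as $\chi$ is below a fixed constant. Since $\|U(t)\|_{H^2}$ is continuous, Proposition \ref{plocal} and continuation give a global solution satisfying \eqref{st1} for small data.

By \eqref{pert}, $\|U_t\|\le C\sqrt\cD$, and hence $\big|\frac d{dt}\|\na U\|^2\big|\le2\|\Delta U\|\|U_t\|\le C\cD$. Thus $\|\na U\|^2\in W^{1,1}(0,\infty)$, and it tends to zero. Now \eqref{st2} follows from \eqref{sob} and \eqref{Nest}.

\emph{Step 2: part (2).} We use the bootstrap method of Guo--Strauss \cite{GS}. Here $\omega>0$, and by Proposition \ref{plinear} there are a lattice vector $k\ne0$ and an eigenpair $L_kU_*=zU_*$ with $\Rea z=\omega$. The equations show that $U_*\in H^2$. Put
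\[
U^L(t)=\eta\Rea\big(e^{zt+ik\cdot(x_2,x_3)}U_*\big),\qquad U(0)=U^L(0).
\]
We normalize $U_*$ so that $\|U^L(t)\|=\eta e^{\omega t}$.

Fix a small $\eta_1$. For $\eta<\eta_1$ define $T$ by $\eta e^{\omega T}=\eta_1$. Consider an interval $[0,t]\subset[0,T]$ on which $\|U(\tau)\|_{H^2}\le\min\{\chi_0,\Xi\}$ and $\|U_{\ne}(\tau)\|\le2\eta e^{\omega\tau}$. There \eqref{apriori} gives $\|U(\tau)\|_{H^2}\le C\eta e^{\omega\tau}$. Since $\|e^{\tau L}\|\le Ce^{3\omega\tau/2}$, \eqref{duh} and \eqref{Nest} give
\[
\|U_{\ne}(t)-U^L(t)\|\le C\eta^2e^{2\omega t}\le C\eta_1\,\eta e^{\omega t}.
\]
For small $\eta_1$ both assumed bounds are strictly improved, so they hold up to time $T$.

Choose a bounded interval $I_0$ with $\|U_*\|_{L^2(I_0)}\ge\frac12\|U_*\|$. The $L^2$ norm of $U_{\ne}(T)$ over $\{x\in I_0\}$ is at least $\eta_1/2-C\eta_1^2\ge\eta_1/4$. This gives \eqref{unst} with $\eta_*$ independent of $\eta$.
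\end{proof}

\begin{proof}[Proof of Theorem \ref{tstab}]
Nonzero lattice vectors have $|k|\ge2\pi\nu/m$. In the original variables, the condition of Proposition \ref{plinear}(2) therefore holds for all of them if $(1-\e)m\le2\pi c_1\sqrt{\mu\nu}$. Since $(1-\e)m=\rho_-|u_{1+}-u_{1-}|$, Theorem \ref{tcrit}(1) applies with $c_*=2\pi c_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tinst}]
If $m\ge\nu$, the lattice has spacing at most $2\pi$, so it contains a vector with $|k|\in[3,10]$. Apply Proposition \ref{peig} with $K=[3,10]$, and then Theorem \ref{tcrit}(2). For the last assertion, note that $m\to\infty$ when $\rho_+\to\infty$ with $\rho_-$ fixed.
\end{proof}

\section{Uniform-in-time $H^2$-estimates}\label{s4}

In this section we prove Proposition \ref{papriori}. Throughout, $\chi$ is small.

\subsection{Estimates for the planar part}
Write $a=\phi^0$ and $b=\psi_1^0$. Integrals in this subsection are over $\R$.

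\begin{lemma}\label{lplanar}
We have
\[
\int_0^T\!\!\int s(a^2+b^2)\,dxdt\le C\|U(0)\|_{H^1}^2+C\chi\Big(\chi^2+\int_0^T\cD\,dt\Big).
\]
\end{lemma}

\begin{proof}
\emph{Step 1: flux variables.} Averaging \eqref{lin} gives
\begin{equation}\label{ab}
\begin{aligned}
a_t&=V(b-a)_x+s(b-a-\dot X)+n_1,\\
b_t&=V(\kappa a-b+b_x)_x+s(b-a-\dot X)+n_2,
\end{aligned}
\end{equation}
where $n=(n_1,n_2)$ is the average of the first two components of $\cN$. Define
\[
N=b-a,\qquad Y=\kappa a-b+a_x .
\]
Subtracting the equations \eqref{ab} gives the first equation below. For the second, use $Y_t=(\kappa-1+\pa_x)a_t-N_t$ and the identity $(\kappa-1+\pa_x)(sf)=sf_x$ from Lemma \ref{lprofile}:
\begin{equation}\label{NY}
\begin{aligned}
\vr N_t+N_x-Y_x-N_{xx}&=\vr(n_2-n_1),\\
\vr Y_t+Y_x-\kappa N_x&=\vr(\kappa n_1-n_2+\pa_xn_1).
\end{aligned}
\end{equation}
The shift has dropped out of the linear terms.

Let $W=1+\delta V$ with $0<\delta<1$. Multiplying \eqref{NY} by $WN$ and $WY/\kappa$, we find
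\[
\frac d{dt}\int\frac{W\vr}2\Big(N^2+\frac{Y^2}\kappa\Big)+\int\Big[WN_x^2+\frac{\delta s}2N^2-\frac12\Big(\frac W\kappa\Big)_xY^2-\delta sN(Y+N_x)\Big]=\mathcal R,
\]
where
\[
\mathcal R=\int W\vr\Big[N(n_2-n_1)+\frac Y\kappa(\kappa n_1-n_2+\pa_xn_1)\Big].
\]
Since $\kappa_x\ge cs$, we have $-(W/\kappa)_x\ge cs$ with $c$ independent of $\delta$. Fix $\delta$ so small that the second integral is at least $c\mathcal E$, where
\[
\mathcal E:=\int\big[N_x^2+s(N^2+Y^2)\big].
\]

\emph{Step 2: the nonlinear terms.} Write $\equiv$ for equality up to $O(\chi\cD)$. The letter $h$ denotes smooth functions of $V$, so that $h_x=O(s)$. By \eqref{Nest},
\[
\|n\|\le C\chi\sqrt\cD,\qquad \int(a^2+b^2)|n|\le C\chi\|U\|_{L^\infty}^2\sqrt\cD\le C\chi^2\cD .
\]
Also $\|a_x\|+\|(hY)_x\|\le C\sqrt\cD$. After we integrate the term containing $\pa_xn_1$ by parts, it follows that $\mathcal R$ is, modulo $O(\chi\cD)$, a sum of terms $\int h\,y\,n_i$ with $y\in\{a,b\}$.

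We insert \eqref{N} and expand $vp'(v)-Vp'(V)=h\phi+O(\phi^2)$. The following contributions are $O(\chi\cD)$.
\begin{itemize}
\item Terms with $\dot X$ are bounded by $C|\dot X|\,\|U\|\,\|\na U\|$.
\item The term $O(s\phi^2)$ contributes at most $C\chi G$.
\item The term $O(\phi^2|\na\phi|)$ contributes at most $C\|U\|_{L^\infty}^2\|U\|\,\|\na\phi\|$.
\item The average of a bilinear term is its value on $U^0$ plus the average of its value on $U_{\ne}$. The latter contributes at most $C\|U\|_{L^\infty}\|U_{\ne}\|\,\|\na U\|_{H^1}$.
\item The term $\int h\,y\,ab_{xx}$ is $O(\chi\cD)$ after an integration by parts.
\end{itemize}
What remains are integrals of $h$ times a quadratic monomial in $(a,b)$ times $a_x$ or $b_x$. For a cubic monomial $M$ we have $\int h\,\pa_xM(a,b)\equiv0$. Therefore
\[
\mathcal R\equiv\int\big(h_1a^2b_x+h_2b^2a_x\big)
\]
for two fixed functions $h_1,h_2$ of $V$. The same observations, applied to \eqref{ab}, give
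\begin{align*}
\frac d{dt}\int\frac{\vr h_1}3a^3&\equiv\int h_1a^2(b_x-a_x)\equiv\int h_1a^2b_x,\\
\frac d{dt}\int\frac{\vr h_2}{3\kappa}b^3&\equiv\int\frac{h_2}\kappa b^2(\kappa a_x-b_x+b_{xx})\equiv\int h_2b^2a_x .
\end{align*}
The two cubic functionals are $O(\chi^3)$. Integrating in time, we obtain
\begin{equation}\label{Eest}
\int_0^T\mathcal E\,dt\le C\|U(0)\|_{H^1}^2+C\chi\Big(\chi^2+\int_0^T\cD\,dt\Big).
\end{equation}

\emph{Step 3: recovery of $a$ and $b$.} By \eqref{X} and \eqref{ab},
\[
\ddot X+\dot X\int s^2=\int s(VN_x+sN+n_1)=O\big(\sqrt{\mathcal E}+\chi\sqrt\cD\big).
\]
Hence $\int_0^T|\dot X|^2dt$ also satisfies the bound \eqref{Eest}. Next, $s(a/s)_x=N+Y$, so
\[
a=\frac{a(t,0)}{s(0)}s+\tilde a,\qquad \tilde a(x)=\int_0^x\frac{s(x)}{s(y)}(N+Y)(y)\,dy .
\]
For $y$ between $0$ and $x$ we have $s(x)/s(y)\le Ce^{-c|x-y|}$. Young's inequality gives $\int s\tilde a^2\le C\mathcal E$, and then \eqref{X} gives $|a(t,0)|\le C(|\dot X|+\sqrt{\mathcal E})$. Since $b=a+N$, we conclude that $\int s(a^2+b^2)\le C(\mathcal E+|\dot X|^2)$.
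\end{proof}

\subsection{Estimates for $\|U\|_{H^2}$}
The next lemma combines the energy method of \cite{MNi}, the effective velocity $u-\nu\na v$ of \cite{WW}, and a weight of the type used in \cite{MZ}. The weight makes smallness of the shock unnecessary.

\begin{lemma}\label{lH2}
We have $\chi^2+\int_0^T\cD\,dt\le C\mathcal M$, where $\mathcal M=\|U(0)\|_{H^2}^2+\int_0^TG\,dt$.
\end{lemma}

\begin{proof}
The computations at top order are justified by the usual mollification.

\emph{Step 1: relative entropy.} Let $Q=-\int_V^v(p(y)-p(V))dy$, which is comparable to $\phi^2$. Its derivative in $V$ at fixed $\phi$ is $O(\phi^2)$. So \eqref{pert} gives
\[
\frac d{dt}\int\rho\Big(Q+\frac{|\psi|^2}2\Big)+\|\dv\psi\|^2+\mu\|\curl\psi\|^2\le CG,
\]
and thus
\begin{equation}\label{e0}
\sup_t\|U\|^2+\int_0^T\|\na\psi\|^2dt\le C\mathcal M .
\end{equation}

\emph{Step 2: the density gradient.} We have $\na(p(v)-p(V))=p'(v)\na\phi+O(s|\phi|)e_1$. Multiplying the second equation of \eqref{pert} by $\rho\na\phi$ gives
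\[
\int|p'(v)||\na\phi|^2\le\frac d{dt}\int\rho\psi\cdot\na\phi-\int\rho\psi\cdot D\na\phi+C\big(\|\na^2\psi\|+\sqrt G\big)\|\na\phi\| .
\]
Moreover,
\[
-\int\rho\psi\cdot D\na\phi=\int\dv(\rho\psi)D\phi+\int\rho\,(\psi\cdot\na u)\cdot\na\phi .
\]
Here $\|D\phi\|+\|\psi\cdot\na u\|\le C(\|\na\psi\|+\sqrt G)$ and $\|\dv(\rho\psi)\|\le C(\|\na U\|+\sqrt G)$. Using \eqref{e0}, we get
\begin{equation}\label{e1}
\int_0^T\|\na\phi\|^2dt\le C\mathcal M+C\sup_t\|\na U\|^2+C\int_0^T\|\na^2\psi\|^2dt .
\end{equation}

\emph{Step 3: second derivatives.} Let $\mathsf R$ denote any term with
\[
\|\mathsf R\|^2\le C\mathcal K,\qquad \mathcal K:=\|\na\phi\|^2+\|\na\psi\|_{H^1}^2+G+\chi^2\cD .
\]
By Sobolev's inequality, the products $|\na\psi||\na^2\phi|$, $|\na U||\na^2\psi|$ and $|\na U|^2$ are of this type. Use $L^\infty\times L^2$ for the first and $L^3\times L^6$ for the other two. Differentiating \eqref{pert} gives, for $i=1,2,3$,
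\begin{align}
D\na\pa_i\phi-v\na\dv\pa_i\psi&=O(s|\na^2\phi|)+\mathsf R,\label{d1}\\
D\pa_i\psi+vp'(v)\na\pa_i\phi-v\cA\pa_i\psi&=\mathsf R.\label{d2}
\end{align}
Hence $H_i=\na\pa_i\phi-\pa_i\psi$ and $H=(H_1,H_2,H_3)$ satisfy
\[
DH_i+v|p'(v)|H_i=\mu v\curl\curl\pa_i\psi+O(s|H|)+\mathsf R .
\]
Multiply by $\rho V^MH_i$, integrate, and sum over $i$. Since $-D(V^M)\ge cMsV^M$ with $c$ independent of $M$, a large fixed $M$ absorbs the term $O(s|H|)$. Since $\curl H_i=-\curl\pa_i\psi$,
\[
\Big|\int V^MH_i\cdot\curl\curl\pa_i\psi\Big|\le C\|\na^2\psi\|\big(\|H\|+\|\na^2\psi\|\big).
\]
Therefore
\[
\frac d{dt}\int\rho V^M|H|^2+c\|H\|^2\le C\mathcal K .
\]
Next, \eqref{d2} can be written as $\pa_t\pa_i\psi-v\cA\pa_i\psi=O(|H|)+\mathsf R$. Multiply by $-\cA\pa_i\psi$ and use $\|\cA f\|\ge\mu\|\na^2f\|$ to get
\[
\frac d{dt}\big(\|\na\dv\psi\|^2+\mu\|\na\curl\psi\|^2\big)+c\|\na^3\psi\|^2\le C\|H\|^2+C\mathcal K .
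\]
Combining these two inequalities with \eqref{e0} and \eqref{e1} yields
\[
\chi^2+\int_0^T\cD\,dt\le C\mathcal M+C\sup_t\|\na U\|^2+C\int_0^T\big(\|\na^2\psi\|^2+\chi^2\cD\big)dt .
\]
Finally, $\|\na U\|^2\le\|U\|\|\na^2U\|$ and $\|\na^2\psi\|^2\le\|\na\psi\|\|\na^3\psi\|$. By \eqref{e0}, Young's inequality and the smallness of $\chi$, the remaining terms are absorbed.
\end{proof}

\subsection{Proof of Proposition \ref{papriori}}
We have $G\le C\int_\R s(a^2+b^2)dx+C\|U_{\ne}\|^2$. Insert Lemma \ref{lplanar} into Lemma \ref{lH2} and take $\chi_0$ small. \qed

\section{Estimates for the non-planar modes}\label{s5}

In this section $\na=(\pa_x,ik)$ with $k\ne0$, and norms are taken over $\R$.

\subsection{Resolvent estimates}

\begin{lemma}\label{lres}
Let $\e\ge1/R$ and $\Rea z\ge0$. For $U$ in the domain of $L_k$, put $f=(z-L_k)U$ and $B=\na\Delta^{-1}\phi$. Then, with constants depending only on $\gamma$ and $R$,
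\begin{gather}
\Rea z\,\|U\|^2+\mu\|\na\psi\|^2\le C\|\sqrt s\,U\|^2+C\|f\|\|U\|,\label{r1}\\
|k|\|B\|\le\|\phi\|,\qquad |z|\|B\|\le C\|U\|+C|k|^{-1}\big(\|sU\|+\|f\|\big),\label{r2}\\
\|\phi\|^2\le C\|\psi\|\big(\|U\|+|z|\|B\|\big)+C\big(\|sU\|+\|f\|\big)\|B\|+C\|f\|\|U\|.\label{r3}
\end{gather}
\end{lemma}

\begin{proof}
For \eqref{r1}, multiply the two equations by $\vr\kappa\bar\phi$ and $\vr\bar\psi$ and take real parts. The pressure terms cancel, and $\kappa_x\le Cs$.

The first bound in \eqref{r2} follows from Plancherel's theorem. For the second, apply $\na\Delta^{-1}$ to
\[
z\phi=\dv\big(V(\psi-\phi e_1)\big)+2s(\psi_1-\phi)+f_\phi .
\]

For \eqref{r3}, introduce the effective viscous flux $g=\dv\psi+\kappa\phi$. The equations read
\begin{align*}
z\vr\phi+\phi_x+(\kappa+s\vr)\phi&=g+s\vr\psi_1+\vr f_\phi,\\
z\vr\psi+\psi_x+s\vr(\phi-\psi_1)e_1&=\na g-\mu\curl\curl\psi+\vr f_\psi .
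\end{align*}
The first gives $c\|\phi\|^2\le\big|\int g\bar\phi\big|+C(\|\psi\|+\|f\|)\|\phi\|$. Since $B$ is a gradient and $\dv B=\phi$, the second gives
\[
\int g\bar\phi=-\int\na g\cdot\bar B=-\int\big(z\vr\psi+\psi_x+s\vr(\phi-\psi_1)e_1-\vr f_\psi\big)\cdot\bar B .
\]
Integrate the term $\psi_x$ by parts and use $\|B_x\|\le\|\phi\|$.
\end{proof}

\subsection{Proof of Proposition \ref{plinear}}
\emph{Part (1).} The computation giving \eqref{r1} shows that $L_k-C$ is dissipative for the inner product with weights $(\vr\kappa,\vr)$, with $C$ independent of $k$. For large real $z$, the operator $z-L_k$ is onto by the method of continuity. Indeed, multiply the coupling terms $V\dv\psi$ and $V\na(\kappa\phi)$ by a parameter in $[0,1]$. Then \eqref{r1} is unchanged, and the equations bound $U$ in $H^1\times(H^2)^3$. When the parameter vanishes, we have a transport operator and an elliptic operator with a bounded coupling. By the Lumer--Phillips theorem each $L_k$ generates a semigroup, and $e^{tL}$ is their direct sum.

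We use the Gearhart--Pr\"uss theorem \cite[Theorem V.1.11]{EN}: a $C_0$-semigroup on a Hilbert space has negative growth bound if the resolvent of its generator exists and is uniformly bounded on $\{\Rea z>0\}$. Apply this to $L-\omega$, where $\omega\ge0$. We obtain $z_n$, nonzero lattice vectors $k_n$, and $U_n$ with
\[
\Rea z_n\downarrow\omega,\qquad \|U_n\|=1,\qquad (z_n-L_{k_n})U_n\to0 .
\]
By \eqref{r1} and \eqref{r2}, $\|\na\psi_n\|$ and $|z_n|\|B_n\|$ are bounded. By \eqref{r3}, no subsequence can satisfy
\begin{equation}\label{imposs}
\|\psi_n\|\to0\quad\text{and}\quad\|sU_n\|\,\|B_n\|\to0 .
\end{equation}

If $|k_n|\to\infty$ along a subsequence, then $\psi_n\to0$ and $B_n\to0$, which is \eqref{imposs}. So we may assume $k_n=k$.

Suppose $|z_n|\to\infty$ along a subsequence. Then $B_n\to0$. The equation shows that $z_n\psi_n$ is bounded in $H^{-1}$, so $\psi_n\to0$ in $L^2$ by interpolation. This is again \eqref{imposs}. So we may assume $z_n\to z$.

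The equations now bound $U_n$ in $H^1\times(H^2)^3$, and a weak limit $U$ solves $L_kU=zU$. If $U=0$, then $\|\sqrt s\,U_n\|\to0$ by local compactness and the decay of $s$. Then \eqref{r1} gives \eqref{imposs} once more. Hence $U\ne0$ and $z\in\Sigma$.

\emph{Part (2).} Let $L_kU=zU$ with $\Rea z\ge0$. Put $S=\sup s\le1$ and $\tau^2=S/(\mu|k|^2)$. Then $S/|k|\le\tau$, and $\tau\le Cc_1$ by Lemma \ref{lprofile}. From \eqref{r1} we get $\|\psi\|\le C\tau\|U\|$. From \eqref{r2} and \eqref{r3} we then get $\|U\|^2\le C(\tau+\tau^2)\|U\|^2$. For small $c_1$ this forces $U=0$. \qed

\section{An unstable eigenvalue for strong shocks}\label{s6}

In this section $k$ denotes the length of the wave vector, and $z\ge0$ is real.

\subsection{Reformulation of the problem}
We look for an eigenfunction whose transverse velocity is parallel to the wave vector. Such a velocity is determined by its transverse divergence, which we call $w$. Put
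\[
j=\vr(\psi_1-\phi),\qquad g=\pa_x\psi_1+w+\kappa\phi,\qquad \Theta=w_x+k^2\psi_1 .
\]
The eigenvalue equations are
\begin{align*}
(z\vr+\pa_x)\phi-sj&=\pa_x\psi_1+w,\\
(z\vr+\pa_x)\psi_1-sj&=g_x-\mu\Theta,\\
(z\vr+\pa_x)w&=-k^2g+\mu\Theta_x .
\end{align*}
Introduce
\[
\Pi=g-\phi,\qquad F=zj-w+\mu\Theta,\qquad \zeta=z\vr\phi-sj .
\]
Using $\psi_1=\phi+Vj$, we find that the eigenvalue equations are equivalent to the following real first order system for $(\Pi,F,\phi,j,w)$, with $d=0$:
\begin{subequations}\label{sys}
\begin{align}
\Pi_x&=F+2\zeta,\label{sa}\\
F_x&=k^2g+z^2\vr^2\phi-d\,\delta_0,\label{sb}\\
\phi_x&=g-\kappa\phi-\zeta,\label{sc}\\
Vj_x&=z\vr\phi-w,\label{sd}\\
\mu w_x&=w+F-zj-\mu k^2(\phi+Vj).\label{se}
\end{align}
\end{subequations}
Here $\delta_0$ is the Dirac mass. We allow a jump $-d$ of $F$ at $x=0$, treat $d\in\R$ as an unknown, and will choose $z$ so that $d=0$. Differentiating \eqref{se} gives
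\begin{equation}\label{weq}
-\mu w_{xx}+w_x+(z\vr+\mu k^2)w=-(1-\mu)k^2g-\mu k^2\kappa\phi+d\,\delta_0 .
\end{equation}

\begin{lemma}\label{ldim}
Let $k>0$ and $z\ge0$. The solutions of \eqref{sys} on $x<0$ that decay at $-\infty$ form a space of dimension two, and they are $O(e^{kx})$. The solutions on $x>0$ that decay at $+\infty$ form a space of dimension three, and they decay exponentially. Both spaces depend continuously on $z$.
\end{lemma}

\begin{proof}
Put $y=z\vr+\xi$. At either end state, the characteristic polynomial in $\xi$ is a multiple of
\[
\big[\mu(\xi^2-k^2)-y\big]\big[(\xi^2-k^2)(y+\kappa)-y^2\big].
\]
If $\xi$ is imaginary, then $\xi^2-k^2<0$, and each factor can vanish only when $\Rea y<0$. But $\Rea y=z\vr\ge0$, so there are no imaginary roots.

We may therefore count roots at $z=0$, $\kappa=1$. There the factors are $\mu\xi^2-\xi-\mu k^2$ and $\xi^3-k^2\xi-k^2$, and each has exactly one root with positive real part. In general, both factors are negative at $\xi=k$, so these two roots are real and exceed $k$. The lemma follows from the standard theory of exponential dichotomies.
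\end{proof}

We now fix the translate of the profile by $V(0)=2\e$, and put $\beta=(1-\e\vr)/s$.

\begin{lemma}\label{lstrong}
For small $\e$ the following hold, with constants depending only on $\gamma$.
\begin{itemize}
\item[(1)] On $x\le0$ we have $s\le e^{x/3}$, $\beta\le Ce^{-x}$ and
\[
c(\e+\min\{|x|,1\})\le V\le2\e+|x| .
\]
As $\e\to0$, $(V,s,\beta)\to(1-e^x,e^x,e^{-x})$ locally uniformly on $x<0$. Also $\kappa\to0$ uniformly on $x\le-\eta$, for each $\eta>0$.
\item[(2)] On $x\ge0$ we have $c\le\e\kappa\le C$, $0<V-\e\le\e e^{-cx/\e}$ and $\beta\le C$. As $\e\to0$, $\beta\to1/\gamma$ uniformly on $x\ge\eta$, for each $\eta>0$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $A\to0$, $p(\e)\to1$, $p(V)=p(\e)(\e/V)^\gamma$ and $\kappa=\gamma p(V)/V$. Thus $s(0)\to1-2^{-\gamma}\ge\frac12$. By concavity in $V$,
\[
\tfrac13(1-V)\le s=(1-V)_x\le1-V\qquad\text{on }x\le0 .
\]
Integrating gives the bounds in (1). The limits follow from \eqref{profile}, because $p(V)$ is bounded and tends to zero for $x<0$. For (2), write $s=(V-\e)(-p'(y)-1)$ with some $y\in(\e,V)\subset(\e,2\e]$.
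\end{proof}

\subsection{The limit problem}
On $x<0$ let $V_0=1-e^x$ and $Q_0=e^{-x}V_0=e^{-x}-1$. Consider
\begin{equation}\label{Jeq}
(Q_0J')'=k^2Q_0J .
\end{equation}
The exponents at $-\infty$ are the roots $\alpha>1$ and $1-\alpha<0$ of $\xi^2-\xi=k^2$. Let $J$ be the solution with $J\sim e^{\alpha x}$ there. Every solution that is bounded at $-\infty$ is a multiple of $J$. Since $Q_0J'\to0$ at $-\infty$, \eqref{Jeq} shows that $J$ and $J'$ are positive.

The point $x=0$ is a regular singular point with double exponent $0$. So $J$ grows at most logarithmically there, and
\[
P:=\lim_{x\uparrow0}V_0J',\qquad I:=\int_{-\infty}^0e^xJ\,dx
\]
are finite and positive. For $\Lambda\ge0$ define
\begin{equation}\label{d0}
d_0(\Lambda)=P+\Lambda^2\big(k^{-2}P+I\big)-I\sqrt{k^2+\Lambda^2/\gamma}.
\end{equation}

\begin{lemma}\label{lsign}
We have $d_0(0)<0$ if and only if $k>2$. In that case $d_0$ has exactly one positive zero $\Lambda_*$, and it changes sign there.
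\end{lemma}

\begin{proof}
By \eqref{Jeq},
\[
\big[Q_0e^{kx}(J'-kJ)\big]'=-kQ_0'e^{kx}J=ke^{(k-1)x}J .
\]
Integrating over $(-\infty,0)$ gives $P=k\int e^{(k-1)x}J\,dx$. Hence
\[
d_0(0)=P-kI=k\int_{-\infty}^0\big(e^{(k-1)x}-e^x\big)J\,dx,
\]
which has the sign of $2-k$. Finally, $d_0$ is a convex function of $\Lambda^2$ that tends to $+\infty$.
\end{proof}

\subsection{Convergence to the limit problem}

\begin{lemma}\label{lconv}
Let $\e_n\to0$, $\mu_n\to0$, $k_n\to k>2$ and $z_n=\Lambda_n\sqrt{\e_n}$, where $0\le\Lambda_n\to\Lambda$. For each $n$ take a nontrivial solution of \eqref{sys}, with jump parameter $d_n$, that decays at both ends. Then $j_n(-1)\ne0$ for large $n$, and
\[
\frac{d_n}{j_n(-1)}\to\frac{d_0(\Lambda)}{J(-1)} .
\]
\end{lemma}

\begin{proof}
It suffices to prove the assertion along a subsequence of any given subsequence. We drop the index $n$ where possible, and constants are independent of $n$. Let
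\[
\vartheta=\max\{1,e^{-x/2}\},\qquad |f|_1=\|\vartheta f\|_{L^1},\qquad |f|_\infty=\|\vartheta f\|_{L^\infty}.
\]
By Lemma \ref{ldim}, all the norms below are finite.

\emph{Step 1: uniform bounds.} Put $E=|g|_1+|d|+|sj|_1$. Equation \eqref{sc} reads $\phi_x+(\kappa+z\vr)\phi=g+sj$, so
\[
(\vartheta|\phi|)_x+(\kappa\vartheta-\vartheta_x)|\phi|\le\vartheta(|g|+s|j|).
\]
We have $-\vartheta_x=\vartheta/2$ on $x<0$ and $\kappa\ge c/\e$ on $x>0$. Therefore
\begin{equation}\label{b1}
|\phi|_\infty+|\phi|_1+|\kappa\phi|_1\le CE,\qquad \int_0^\infty|\phi|\,dx\le C\e E .
\end{equation}
By Lemma \ref{lstrong}, $\vr\le C$ on $x\le-1$, $\vr\le C/(\e+|x|)$ on $[-1,0]$, and $\vr\le1/\e$ on $x\ge0$. Hence
\begin{equation}\label{b2}
|z\vr\phi|_1\le C\sqrt\e\,|\log\e|\,E,\qquad |z^2\vr^2\phi|_1\le CE .
\end{equation}

By the maximum principle, the Green function of the operator in \eqref{weq} lies between $0$ and $\min\{1,e^{(x-y)/\mu}\}$, which is the Green function of $-\mu\pa_x^2+\pa_x$. This bound is at most $\vartheta(y)/\vartheta(x)$. So
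\begin{equation}\label{b3}
|w|_\infty\le C\big(|g|_1+|d|+\mu E\big).
\end{equation}

Integrating \eqref{sd} from $-\infty$ gives
\begin{equation}\label{b4}
\vartheta|j|\le C_\eta\big(|z\vr\phi|_1+|w|_\infty\big)\qquad\text{on }x\le-\eta,\text{ for each }\eta>0 .
\end{equation}
For $-1\le y\le0$ put $\tau=\e+|y|$. Fubini's theorem and \eqref{sd} give
\begin{equation}\label{b5}
\begin{aligned}
\int_y^\infty s|j|\,dx&\le\int_\R\big(V(\max\{x,y\})-\e\big)\,\vr\,\big(|z\vr\phi|+|w|\big)dx\\
&\le|z\vr\phi|_1+C\tau(1+|\log\tau|)|w|_\infty .
\end{aligned}
\end{equation}
Indeed, the factor $(V(\max\{x,y\})-\e)\vr(x)$ is at most $1$. By Lemma \ref{lstrong}, its integral against $1/\vartheta$ is at most $C\tau(1+|\log\tau|)$ over $x<y$, at most $|y|$ over $(y,0)$, and at most $C\e$ over $x>0$.

From \eqref{b2}--\eqref{b5} we obtain $|sj|_1\le C(|g|_1+|d|)+o(1)E$. Thus $E\le C(|g|_1+|d|)$ for large $n$. If $E=0$ the solution is trivial, so we may normalize
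\begin{equation}\label{norm}
|g|_1+|d|=1 .
\end{equation}
Then $|F|_\infty\le C$ by \eqref{sb}, and $|\Pi|_1\le C$. By \eqref{b2}, \eqref{b4} and \eqref{b5}, the functions $\zeta_n$ are bounded in $|\cdot|_1$, are uniformly integrable on compact sets, and tend to zero in $L^1(0,\infty)$.

\emph{Step 2: the region $x<0$.} By \eqref{sa}, a subsequence of $\Pi_n$ converges locally uniformly on $\R$. On compact subsets of $x<0$, the functions $F_n,\phi_n,j_n$ and their derivatives are bounded, so we may assume that they converge uniformly there. By \eqref{se}, the weak limit of $w_n$ is $-F$. The limit satisfies
\[
g_x=g+F-e^xj,\qquad F_x=k^2g,\qquad \phi_x=g+e^xj,\qquad V_0j_x=F .
\]
At $-\infty$, $g$ is integrable and $F,\phi,j$ tend to zero.

These equations show that $g-V_0j-k^{-2}F$ is constant, hence zero. So $F_x=F+k^2V_0j$, which is \eqref{Jeq} for $j$. Thus $j=tJ$ for some $t\in\R$. Letting $x\uparrow0$, we find
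\begin{equation}\label{trace}
F(0-)=tP,\qquad g(0-)=tk^{-2}P,\qquad \phi(0-)=t(k^{-2}P+I),\qquad \Pi(0)=-tI .
\end{equation}

\emph{Step 3: the thin layer and the region $x>0$.} The term $z^2\vr^2\phi$ in \eqref{sb} concentrates at $x=0$, and we remove it by an exact identity. Equation \eqref{sc} and $s_x=(1-\kappa)s$ give $(\phi/s)_x=(\Pi-\zeta)/s$. Since $\vr_x=s\vr^2$, it follows that
\[
(\beta\phi)_x=-\e\vr^2\phi+\beta(\Pi-\zeta).
\]
So $\hat F_n=F_n+\Lambda_n^2\beta_n\phi_n$ satisfies
\begin{equation}\label{Fhat}
\pa_x\hat F_n=k_n^2g_n+\Lambda_n^2\beta_n(\Pi_n-\zeta_n)-d_n\delta_0 .
\end{equation}
Apart from the Dirac mass, the right side is uniformly integrable on compact sets. Hence $\hat F_n$ is equicontinuous on $[-1,0)$, and \eqref{trace} gives
\[
\hat F_n(0-)\to t\big[P+\Lambda^2(k^{-2}P+I)\big].
\]

Put $q=\sqrt{k^2+\Lambda^2/\gamma}$. On $x>0$, the functions $\phi_n$, $\zeta_n$ and $(\beta_n-1/\gamma)\Pi_n$ tend to zero in $L^1$. By \eqref{sa} and \eqref{Fhat},
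\begin{equation}\label{down}
(\hat F_n\pm q\Pi_n)_x=\pm q(\hat F_n\pm q\Pi_n)+o(1)\qquad\text{in }L^1(0,\infty).
\end{equation}
The solution decays at $+\infty$. Integrating the equation with the upper sign backwards shows that $\hat F_n+q\Pi_n$ tends to zero in $L^1(0,\infty)$ and at $x=0+$. Therefore
\begin{equation}\label{dlim}
d_n=\hat F_n(0-)-\hat F_n(0+)=\hat F_n(0-)+q\Pi_n(0)+o(1)\to t\,d_0(\Lambda).
\end{equation}

\emph{Step 4: the limit is not zero.} Suppose $t=0$. Then $d_n$, $\Pi_n(0)$ and $\hat F_n(0+)$ tend to zero. Integrating \eqref{down} with the lower sign forwards, we get $\Pi_n\to0$ in $L^1(0,\infty)$. Hence $g_n\to0$ in $L^1(0,\infty)$. By bounded convergence, $g_n\to0$ in $L^1(-1,0)$ as well.

On $x<-1$ we have
\[
\pa_xg_n=g_n+F_n+(\zeta_n-\kappa_n\phi_n),\qquad \pa_xF_n=k_n^2g_n+z_n^2\vr_n^2\phi_n .
\]
The terms $\zeta_n-\kappa_n\phi_n$ and $z_n^2\vr_n^2\phi_n$ tend to zero in $L^1((-\infty,-1);\vartheta\,dx)$. For the part $s_nj_n$ this follows from \eqref{b4}, the bound $s_n\le e^{x/3}$ and dominated convergence. For the other parts it follows from \eqref{b1} and Lemma \ref{lstrong}.

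The constant matrix of this system has eigenvalues tending to $\alpha>1$ and $1-\alpha<0$. Integrate the first characteristic component backwards from $x=-1$, where $(g_n,F_n)\to0$, and the second forwards from $-\infty$. This gives $\int_{-\infty}^{-1}\vartheta|g_n|\,dx\to0$. Altogether $|g_n|_1+|d_n|\to0$, which contradicts \eqref{norm}.

So $t\ne0$. Since $j_n(-1)\to tJ(-1)$, the lemma follows from \eqref{dlim}.
\end{proof}

\subsection{Proof of Proposition \ref{peig}}
Suppose the proposition is false. Then there are $\e_n,\mu_n\to0$ and $k_n\to k>2$ for which no positive eigenvalue exists. Choose $0<\Lambda^-<\Lambda_*<\Lambda^+$, and take $z=\Lambda\sqrt{\e_n}$ with $\Lambda\in[\Lambda^-,\Lambda^+]$.

By Lemma \ref{ldim}, a decaying solution of \eqref{sys} is determined by $2+3$ coefficients and the number $d$, subject to five matching conditions at $x=0$. Add the condition $j(-1)=J(-1)$. This is a real linear system of six equations in six unknowns, and it depends continuously on $\Lambda$. By Lemma \ref{lconv}, for all large $n$ and all $\Lambda\in[\Lambda^-,\Lambda^+]$ the homogeneous system has only the zero solution.

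The system therefore defines a continuous real function $d_n(\Lambda)$. By Lemma \ref{lconv} again, $d_n(\Lambda^\pm)\to d_0(\Lambda^\pm)$. These two limits have opposite signs by Lemma \ref{lsign}. So for large $n$, $d_n$ vanishes at some $\Lambda\in(\Lambda^-,\Lambda^+)$. The corresponding solution is smooth, nontrivial and exponentially decaying. It is an eigenfunction with eigenvalue $\Lambda\sqrt{\e_n}>0$, which is a contradiction. \qed

\begin{remark}
The numbers $\Lambda^\pm$ can be taken arbitrarily close to $\Lambda_*$. Hence, for fixed $k>2$, there is an eigenvalue $z=(\Lambda_*+o(1))\sqrt\e$ as $\e,\mu\to0$. In the original variables, the condition on the wave number is $|k|>2m/(2\mu+\lambda)$. Proposition \ref{peig} does not use periodicity, so these shocks are also linearly unstable in $\R^2$ and $\R^3$.
\end{remark}

\end{document}
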